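\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{ex}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Graded Clifford modules and sums-of-squares formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, over every field of characteristic not $2$, exactly which
sums-of-squares formulas of type $[r,s,n]$ exist in the range
$n\le r+s-6\log_2r-305$. Up to the logarithmic term, this is the whole range
in which the theorem of Dugger and Isaksen gives a necessary condition. We
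also obtain lower bounds far beyond $r+s$. For large $r$ one has
$n\ge(1+c_L)s$ whenever $s\le r^L$, and $n\ge(\sqrt2-o(1))s$ when
$s=o(r^{3/2})$. The proofs use graded modules over a Clifford algebra.
\end{abstract}

\maketitle

\section{Introduction}

Fix a field $F$ of characteristic different from $2$. One says that a
\textbf{sums-of-squares formula} of type $[r,s,n]$ exists over $F$ if there are
bilinear forms $z_1,\dots,z_n$ in $x$ and $y$, with coefficients in $F$, such that
\[
(x_1^2+\cdots+x_r^2)(y_1^2+\cdots+y_s^2)=z_1^2+\cdots+z_n^2.
\]
This forces $n\ge r$ and $n\ge s$. Hurwitz's problem is to find the types that
occur. In this paper we solve it for nearly all $n$ below $r+s$, and we give
new obstructions above $r+s$.

\medskip

The case $n=s$ was settled by Hurwitz and Radon. Let $\delta(1),\dots,\delta(8)$
be $1,2,4,4,8,8,8,8$, and put $\delta(r+8)=16\,\delta(r)$. Then the type $[r,n,n]$
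occurs exactly when $\delta(r)$ divides $n$. The cases $n-s\le2$ are understood
over all fields, through work beginning with Adem \cite{A}; see
\cite[Ch.~14]{Sh}. Lam and Yiu \cite{LY} treated $n-s\le5$ over the reals.

For larger $n-s$, the standard necessary conditions come from topology.
Dugger and Isaksen carried three of them to positive characteristic: Hopf's
condition \cite{DI1}, Atiyah's $K$-theory condition \cite{DI2}, and the $BP2$
condition of Davis \cite{D,DI3}. Xie \cite{X} did the same using Hermitian
$K$-theory. None of these says anything once $n\ge r+s-1$. Moreover, no
condition independent of $F$ can be both necessary and sufficient in general:
Zhang and Zhu \cite{ZZ} recently showed that $[12,12,18]$ occurs over
$\mathbb C$ but not over $\mathbb R$.

\medskip

Our approach is algebraic. We view a formula as a module with three graded
pieces over the algebra with relations $v^2=q(v)t$, where $q$ is the sum of $r$
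squares and $t$ has degree $2$. The argument has four steps.
\begin{enumerate}[(1)]
\item Using a generic isotropic vector, we trade two of the $r$ variables for
one more graded piece. The dimensions are roughly halved, and the kernel of
$t$ remains comparable to $n-s$.
\item If the pieces of a graded module have dimension well below
$\binom rk^{1/2}$, then $t^k$ acts on it as zero.
\item Applied to the kernel of $t^{k+1}$, step (2) shows that a long module
from step (1) has a Hurwitz--Radon formula as a large subquotient. Hence $s$ is
close to a multiple of $\delta(r)$.
\item The theorems of Dugger and Isaksen then locate this multiple exactly.
\end{enumerate}

\begin{thm}\label{thm:exact}
Suppose that $n\le r+s-6\log_2r-305$. A sums-of-squares formula of type
$[r,s,n]$ exists over $F$ if and only if there is a multiple $D$ of $\delta(r)$
with $s\le D\le n$.
\end{thm}

In particular the answer in this range does not depend on $F$. The main theorem
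of \cite{DI3} is a necessary condition for odd $r,s,n$ with $n\le r+s-3$, so
Theorem~\ref{thm:exact} replaces it by a complete criterion outside a strip of
logarithmic width. Such a strip is unavoidable for this criterion: the
coefficient $6$ cannot be lowered below $2$ (Example~\ref{ex:log}).

Steps (1)--(3) use no topology, and they remain effective when $n>r+s$. Write
$d(r,s)$ for the distance from $s$ to the nearest multiple of $\delta(r)$.

\begin{thm}\label{thm:linear}
For every integer $L\ge1$ there is $c_L>0$, independent of $F$, such that every
sums-of-squares formula of type $[r,s,n]$ satisfies
\[
n-s\ \ge\ c_L\min\{d(r,s),\,r^L\}.
\]
\end{thm}

This is sharp up to the value of $c_L$ when $s$ lies just below a multiple of
$\delta(r)$, and it is false without a cutoff (Example~\ref{ex:cutoff}). If
$s\le r^L$ and $r$ is large then $d(r,s)=s$, and the theorem reads
$n\ge(1+c_L)s$. For smaller $s$ we obtain a good constant.

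\begin{thm}\label{thm:sqrt}
For every $\epsilon>0$ there is $c>0$, independent of $F$, such that every
sums-of-squares formula of type $[r,s,n]$ with $s\le c\,r^{3/2}$ satisfies
$n\ge(\sqrt2-\epsilon)s$.
\end{thm}

As an illustration, take the type $[1001,\,2^{400}-599,\,2^{400}+1]$. It passes
the tests of \cite{DI1} and \cite{DI3} (Example~\ref{ex:pass}), and those of
\cite{DI2,X} are vacuous for it. Since $\delta(1001)=2^{500}$,
Theorem~\ref{thm:exact} shows that it occurs over no field of characteristic
different from $2$.

\begin{remark}
We do not determine the types inside the logarithmic strip, although
Theorem~\ref{thm:linear} confines all types with $n\le r+s$ to $O(r)$ residues
of $s$ modulo $\delta(r)$. Nor do we prove that $n/s$ tends to infinity when
$r=s$ does.
\end{remark}

\subsection{Organization}
Section~\ref{sec:two} recalls the three known theorems that we use and derives a
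numerical consequence. Section~\ref{sec:main} introduces the graded modules and
proves Theorems~\ref{thm:exact} and \ref{thm:linear}, assuming two propositions.
These are established in Sections~\ref{sec:derived} and \ref{sec:small}. The
last section also contains the proof of Theorem~\ref{thm:sqrt}.

\section{Sums-of-squares and powers of two}\label{sec:two}

A formula of type $[r,s,n]$ restricts to one of type $[r',s',n']$ whenever
$r'\le r$, $s'\le s$ and $n'\ge n$. Formulas of types $[r,s,n]$ and $[r,s',n']$
add up to one of type $[r,s+s',n+n']$. Note also that $\delta(r)$ is a power of
$2$, with $\delta(r)\ge r$ and $\delta(r)\ge2^{(r-2)/2}$.

\begin{thm}[Hurwitz--Radon; see \cite{Sh}]\label{thm:HR}
A formula of type $[r,n,n]$ exists over $F$ if and only if $\delta(r)$ divides $n$.
\end{thm}

\begin{thm}[The Hopf condition \cite{DI1}]\label{thm:hopf}
If a formula of type $[r,s,n]$ exists over $F$, then $\binom ni$ is even for
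$n-s<i<r$.
\end{thm}

The next statement is the main theorem of \cite{DI3}, with its integer vectors
written as polynomials.

\begin{thm}[Dugger--Isaksen]\label{thm:DI}
Suppose that a formula of type $[2a+1,2b+1,2m-1]$ exists over $F$, with
$\max\{a,b\}<m\le a+b$, and put $h=a+b-m$. Then
\[
\sum_{i=0}^h(-1)^i\binom m{a-i}z^i
\]
lies in the additive subgroup of $\Z[z]/(z^{h+1})$ generated by
\begin{enumerate}[(a)]
\item the constant $2$;
\item $2^{\lfloor i/2\rfloor+1}z^i(1-z)^{-\lceil i/2\rceil}$, for
$1\le i<h+1-\lfloor\frac{h+1}3\rfloor$;
\item $2^{h+1-i}z^i$, for $h+1-\lfloor\frac{h+1}3\rfloor\le i\le h$.
\end{enumerate}
\end{thm}

\begin{ex}\label{ex:pass}
The generator with leading term in degree $i$ is a divisor of $2^{h+1}$ times
$z^i+(\text{higher terms})$. So the subgroup contains every multiple of
$2^{h+1}$. For the type $[1001,2^{400}-599,2^{400}+1]$ we have $m=2^{399}+1$ and
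$h=199$. The coefficients $\binom m{301},\dots,\binom m{500}$ are all divisible by
$2^{391}$, so Theorem~\ref{thm:DI} gives no obstruction. Neither does
Theorem~\ref{thm:hopf}, since $\binom{2^{400}+1}i$ is even for $1<i<2^{400}$.
\end{ex}

We use Theorem~\ref{thm:DI} only through the following corollary. The reduction
to a single binomial coefficient follows Davis \cite{D}.

\begin{cor}\label{cor:two}
Suppose that a formula of type $[r,s,n]$ exists over $F$, and that
$r+s-n\ge6k+5$ for an integer $k\ge1$. Then the interval $[s-2k,\,n+2k+2]$
contains a multiple of $2^{k+2}$.
\end{cor}

\begin{proof}
Put $b=\lfloor\frac{s-1}2\rfloor$, $m=\lfloor\frac n2\rfloor+1$ and $a=m-b+3k$.
Then $2a+1\le n-s+6k+5\le r$, so the formula restricts to type
$[2a+1,2b+1,2m-1]$. In particular $a,b<m$, and Theorem~\ref{thm:DI} applies with
$h=3k$. The generators (b) are those with $1\le i\le2k$.

Let $\lambda(f)$ be the coefficient of $z^{2k}$ in $(1-z)^kf$. This functional
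vanishes on the generators (a) and (c). Multiplying the $i$th generator (b) by
$(1-z)^k$ gives a polynomial of degree $k+\lfloor i/2\rfloor$. Hence $\lambda$
vanishes on it unless $i=2k$, and that generator is divisible by $2^{k+1}$. It
follows that $2^{k+1}$ divides
\[
\sum_{l=0}^k\binom kl\binom m{a-2k+l}=\binom{m+k}{a-k}.
\]

By Kummer's theorem, adding $a-k$ to $b-k$ in base $2$ produces at least $k+1$
carries. One of them goes into a digit of weight at least $2^{k+1}$, so the
interval $[b-k+1,\,m+k]$ contains a multiple of $2^{k+1}$. Now double this
multiple, and use $2b\ge s-2$ and $2m\le n+2$.
\end{proof}

\section{The main results}\label{sec:main}

A formula over $F$ is also a formula over the algebraic closure. In proving
necessary conditions we may therefore assume that $F$ is algebraically closed,
and we do so from now on. All vector spaces are finite-dimensional.

\subsection{Chains}
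Let $V$ carry a nondegenerate quadratic form $q$, and put
$b(u,v)=q(u+v)-q(u)-q(v)$. A \textbf{unit vector} is a vector with $q(v)=1$.

\begin{defn}
A \textbf{chain} of length $\ell\ge2$ over $V$ consists of vector spaces
$M_0,\dots,M_\ell$, bilinear maps $V\times M_j\to M_{j+1}$ for $j<\ell$, and
linear maps $t\colon M_j\to M_{j+2}$ for $j\le\ell-2$, such that
\[
v(vy)=q(v)\,ty.
\]
A \textbf{form of sign} $\sigma=\pm1$ on the chain is a family of perfect pairings
$M_j\times M_{\ell-j}\to F$ with $\pair{vy}{y'}=\pair y{vy'}$ and
$\pair y{y'}=\sigma\pair{y'}y$.
\end{defn}

Chains are truncated modules over the homogeneous Clifford algebra, which is
familiar from the study of modules on quadrics \cite{BEH}. They satisfy
$uv+vu=b(u,v)t$. We have $t=v^2$ for every unit vector $v$, and unit vectors span
$V$, so $t$ commutes with $V$.

A formula of type $[r,s,n]$ can be written $z=A(x)y$, where $A(x)$ is an
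$n\times s$ matrix of linear forms and $A(x)^TA(x)=q(x)I$. Thus
\[
F^s\xrightarrow{\ A(v)\ }F^n\xrightarrow{\ A(v)^T\ }F^s
\]
is a chain of length $2$ over $F^r$ in which $t$ is the identity. The dot
products give it a form of sign $+1$.

Here are the two facts about chains on which the argument rests.

\begin{prop}\label{prop:long}
Suppose that a formula of type $[r,s,s+e]$ exists, and let $0\le2i<r$. Then there
is a chain $M$ of length $\ell=i+2$ over a space of dimension $r-2i$ with the
following properties.
\begin{enumerate}[(i)]
\item $M$ has a form, whose sign is $+1$ if $4$ divides $i$.
\item Every unit vector is injective on $M_0$. Its kernel has dimension at most
$e$ on $M_1$, and at most $(i+1)e$ on each $M_j$ with $j<\ell$.
\item $\dim M_1-\dim M_0\le(i+1)e$.
\item $0\le s-2^i\dim M_0\le i\,2^ie$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:small}
Let $X$ be a chain of length $2k$ over $V$, with $\dim X_j\le R$ for all $j$. If
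$\binom{\dim V}k>(k+1)R^2$, then $t^k\colon X_0\to X_{2k}$ is zero.
\end{prop}

\subsection{The main argument}
Granting these propositions, we prove an explicit version of
Theorem~\ref{thm:linear}.

\begin{thm}\label{thm:explicit}
Suppose that a formula of type $[r,s,s+e]$ exists. Let $k\ge1$ be an integer such
that $r>12k+8$ and
\[
\binom{r-12k-8}k>144\,(k+1)^5e^2.
\]
Then $d(r,s)\le576\,(k+1)^2\,64^k\,e$.
\end{thm}

\begin{proof}
Let $i$ be whichever of $6k+2$ and $6k+4$ is divisible by $4$. Take the chain $M$
of length $\ell=i+2$ given by Proposition~\ref{prop:long}, and put
$E=(i+1)e\le6(k+1)e$. For a unit vector $v$, each map
$v\colon M_j\to M_{j+1}$ has kernel of dimension at most $E$. Because of the form,
the same bound holds for the cokernels.

For $0\le j\le\ell-2k-2$, let $X_j$ be the kernel of $t^{k+1}=v^{2k+2}$ on $M_j$.
These spaces form a chain, and their dimensions are at most $(2k+2)E$. Since
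\[
(k+1)(2k+2)^2E^2\le144(k+1)^5e^2<\binom{r-2i}k,
\]
Proposition~\ref{prop:small} applies to $X_j,\dots,X_{j+2k}$ whenever these are
defined. Therefore
\begin{equation}\label{eq:fitting}
\ker\bigl(t^{k+1}|M_j\bigr)=\ker\bigl(t^k|M_j\bigr)
\qquad\text{for }0\le j\le\ell-4k-2.
\end{equation}

Let $c=\ell/2-k$. Since $\ell\ge6k+4$, we have $1\le c\le\ell-4k-2$. The quotients
\[
N_j=M_j/\ker\bigl(t^k|M_j\bigr),\qquad j=c-1,\ c,\ c+1,
\]
form a chain of length $2$, and $(y,y')=\pair{t^ky}{y'}$ is a form of sign $+1$ on
it. A unit vector $v$ is injective on $N_{c-1}$ and on $N_c$. Indeed, $t^kvy=0$
implies $t^{k+1}y=0$, and then $t^ky=0$ by \eqref{eq:fitting}. But $N_{c-1}$ and
$N_{c+1}$ are dual, so all three spaces have the same dimension $m$, and
$t\colon N_{c-1}\to N_{c+1}$ is bijective.

Consequently $(ty,y')$ is a nondegenerate symmetric form on $N_{c-1}$, and
$(vy,vy)=q(v)(ty,y)$ for every vector $v$. In orthonormal bases this is a formula
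of type $[r-2i,m,m]$, unless $m=0$. In either case $\delta(r-2i)$ divides $m$, by
Theorem~\ref{thm:HR}. As $8$ divides $2i$, we have $\delta(r)=2^i\delta(r-2i)$. So
$2^im$ is a multiple of $\delta(r)$.

Finally $|\dim M_c-\dim M_0|\le cE$ and $0\le\dim M_c-m\le2kE$, which gives
$|m-\dim M_0|\le\ell E$. By Proposition~\ref{prop:long}(iv),
\[
|s-2^im|\le2^i\bigl(i+(i+2)(i+1)\bigr)e\le2^i(i+2)^2e
\le2^{6k+4}\cdot36(k+1)^2e.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Put $e=n-s$. Taking $c_L\le1$, we may assume that $e\le r^L$. The hypotheses of
Theorem~\ref{thm:explicit} then hold with $k=2L+1$ for all $r$ beyond some
$r_0(L)$, and they give the required bound. For $r\le r_0(L)$ the number $d(r,s)$
is at most $\delta(r_0(L))$, and it is zero when $e=0$ by Theorem~\ref{thm:HR}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
If $D$ exists, then a formula of type $[r,D,D]$ exists over the original field,
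and it restricts to type $[r,s,n]$.

Conversely, suppose that a formula exists. Put $e=n-s\ge0$ and
$k=\lceil\log_2r\rceil+49$. The hypothesis gives $r-e\ge6k+5$ and $r\ge340$. The
inequality $\binom{r-80}6>144\cdot7^5r^2$ holds at $r=340$, and hence for all
$r\ge340$. So Theorem~\ref{thm:explicit}, with $6$ in place of $k$, shows that the
multiple $D\ge0$ of $\delta(r)$ nearest to $s$ satisfies
$|s-D|\le28224\cdot2^{36}\,r$.

Corollary~\ref{cor:two} provides a multiple $D'$ of $2^{k+2}$ in
$[s-2k,\,n+2k+2]$. Then $|D'-s|\le r$, so $|D-D'|<2^{51}r\le2^{k+2}$. Also
$\delta(r)\ge2^{3k+1}$, so $2^{k+2}$ divides $D$. Hence $D=D'$, and
\[
s-2k\le D\le n+2k+2.
\]

It remains to remove the two margins. Recall that $\binom ni$ is odd exactly when
every binary digit of $i$ is at most the corresponding digit of $n$. If $D<s$,
then $i=n-D$ satisfies $e<i<r\le\delta(r)$. So $\binom ni$ is odd, contrary to
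Theorem~\ref{thm:hopf}.

If $D>n$, let $2^j$ be the least power of $2$ with $2^j\ge D-n$. Then
$2^j\le4k+2$, and the digits of $n$ of weights $2^j,2^{j+1},\dots,\delta(r)/2$ all
equal $1$. There are at least $6k+4$ integers $i$ with $e<i<r$, so one of them is
divisible by $2^j$. For this $i$ the number $\binom ni$ is odd, which is again
impossible.
\end{proof}

The next two examples limit how far these results can be improved.

\begin{ex}\label{ex:log}
Let $r=2^j$ with $j\ge4$, so that $r<\delta(r)$. Since $\delta(2j)$ divides $r$,
there is a formula of type $[r,2j,r]$, and hence one of type $[r,D+2j,D+r]$ for
every multiple $D\ge0$ of $\delta(r)$. Here $n=r+s-2\log_2r$, yet no multiple of
$\delta(r)$ lies between $s$ and $n$.
\end{ex}

\begin{ex}\label{ex:cutoff}
If $D>0$ is a multiple of $\delta(r)$ and $0\le D-s\le\delta(r)/2$, then the type
$[r,s,D]$ occurs and has $n-s=d(r,s)$.

On the other hand, $(n-s)/d(r,s)$ can be arbitrarily small. Let $r=2m$ with $m$
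divisible by $4$, so that $\delta(r)=2^{m-1}$. The hyperbolic space
$F^m\oplus(F^m)^*$ acts on $\Lambda=\Lambda^*F^m$ by exterior products and
contractions, with $v^2=q(v)$. This action is self-adjoint for a symmetric form
that pairs $\Lambda^j$ perfectly with $\Lambda^{m-j}$ \cite{C}. For each $h\ge0$ it
restricts to a formula whose second and third spaces are
\[
\bigoplus_{j\text{ even},\ |j-m/2|\le2h}\Lambda^j
\qquad\text{and}\qquad
\bigoplus_{j\text{ odd},\ |j-m/2|\le2h+1}\Lambda^j .
\]
The alternating sum of dimensions telescopes to
$n-s=2\binom{m-1}{m/2+2h+1}=O(\delta(r)/\sqrt r)$. As $h$ grows, $s$ rises to
$\delta(r)$ in steps of size $O(\delta(r)/\sqrt r)$. So we can arrange that
$d(r,s)\sim\delta(r)/2$ as $r\to\infty$.
\end{ex}

\section{Derived chains}\label{sec:derived}

In this section we prove Proposition~\ref{prop:long}. The only geometry needed is
the following standard fact, which for linear spaces of matrices goes back to
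Flanders \cite{F}.

\begin{lemma}\label{lem:generic}
Let $\phi\colon U\to\Hom(P,Q)$ be linear, and let $Y\subseteq U$ be a subvariety.
Suppose that the rank of $\phi$ on $Y$ is greatest at the point $x$. Then
$\phi(u)$ maps the kernel of $\phi(x)$ into the image of $\phi(x)$, for every $u$
in the tangent space $T_xY$.
\end{lemma}

\begin{proof}
Choose bases in which
$\phi(x)=\bigl(\begin{smallmatrix}I&0\\0&0\end{smallmatrix}\bigr)$. The minors
obtained by adding one row and one column to the upper left block vanish on $Y$.
Their derivatives at $x$ in the direction $u$ are the entries of the lower right
block of $\phi(u)$.
\end{proof}

\subsection{The construction}
Let $M$ be a chain of length $\ell$ over $V$, with $\dim V\ge3$. The cone $q=0$ is
irreducible. So it contains a vector $x\ne0$ whose rank $\rho_j$ on $M_j$ is, for
every $j<\ell$, the greatest among isotropic vectors. The tangent space to the
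cone at $x$ is $x^\perp$. Let $V'$ be a complement to $Fx$ in $x^\perp$; it is
nondegenerate, of dimension $\dim V-2$. For $v\in V'$ we have $vx=-xv$, and
Lemma~\ref{lem:generic} gives
\begin{equation}\label{eq:generic}
v\cdot\ker(x|M_j)\subseteq xM_j\qquad(0\le j<\ell).
\end{equation}

The \textbf{derived chain} $M'$ has the spaces
\[
M'_0=\ker(x|M_0),\qquad M'_j=xM_{j-1}\quad(1\le j\le\ell),\qquad
M'_{\ell+1}=M_\ell/xM_{\ell-1}.
\]
The subspaces $M'_j\subseteq M_j$ with $j\le\ell$ are preserved by $V'$, by
\eqref{eq:generic} for $j=0$ and by anticommutativity for $j>0$. They are then
preserved by $t$ as well, since $V'$ contains a unit vector.

For $y\in M_\ell$, we use the symbol $xy$ for the class of $y$ in $M'_{\ell+1}$.
Define the maps into $M'_{\ell+1}$ by
\[
v(xy)=-x(vy),\qquad t(xy)=x(ty),
\]
which are the rules already valid in lower degrees. The first map is well defined
by \eqref{eq:generic} with $j=\ell-1$. It satisfies $v(v(xy))=q(v)\,x(ty)$, and
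taking $v$ to be a unit vector shows that the second map is well defined too. So
$M'$ is a chain of length $\ell+1$ over $V'$.

\begin{lemma}\label{lem:form}
If $M$ has a form of sign $\sigma$, then $M'$ has a form of sign
$\sigma'=(-1)^{\ell+1}\sigma$.
\end{lemma}

\begin{proof}
For $0\le j\le\ell$, $w\in M'_j$ and $y\in M_{\ell-j}$, put
\[
\pair w{xy}'=(-1)^j\pair wy.
\]
Since $x$ is self-adjoint, the annihilator of $M'_j$ in $M_{\ell-j}$ is
$xM_{\ell-1}$ when $j=0$, and is the kernel of $x$ when $j>0$. So these pairings
are well defined and perfect. If $j>0$ and $w=xy_0$, then
\[
\pair{xy}w'=(-1)^{\ell+1-j}\pair{xy}{y_0}
=(-1)^{\ell+1-j}\sigma\pair wy=\sigma'\pair w{xy}'.
\]
We define the remaining pairing, on $M'_{\ell+1}\times M'_0$, by this same
symmetry. For $j<\ell$, $w\in M'_j$, $y\in M_{\ell-j-1}$ and $v\in V'$, we have
\[
\pair{vw}{xy}'=(-1)^{j+1}\pair w{vy}=\pair w{-x(vy)}'=\pair w{v(xy)}'.
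\]
Self-adjointness for $w\in M'_\ell$ follows from the case $j=0$ by symmetry.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:long}]
Start with the chain of the formula, which settles the case $i=0$, and pass to
the derived chain $i$ times. By Lemma~\ref{lem:form}, any four consecutive steps
change the sign exactly twice. This proves (i).

Suppose that $M$ satisfies (ii)--(iv) for some $i$ with $r-2i\ge3$. A unit vector
$v$ is the sum of the two isotropic vectors $\frac12(v\pm\sqrt{-1}\,u)$, where $u$
is a unit vector orthogonal to $v$. So (ii) gives $2\rho_1\ge\dim M_1-e$. Since
$x^2=0$ we also have $\rho_0+\rho_1\le\dim M_1$, and therefore
$2\rho_0\le\dim M_1+e$. It follows that
\[
g:=\dim M'_1-\dim M'_0=2\rho_0-\dim M_0\le(i+2)e,
\]
which is (iii) for $M'$.

Let $v\in V'$ be a unit vector. For $j<\ell$, its kernel on $M'_j$ is contained in
its kernel on $M_j$. In particular $v\colon M'_0\to M'_1$ is injective, with
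cokernel of dimension $g\ge0$. The form identifies the dual of this cokernel with
the kernel of $v$ on $M'_\ell$. This proves (ii) for $M'$.

Finally, $\dim M_0=\dim M'_0+\dim M'_1=2\dim M'_0+g$. So
\[
s-2^{i+1}\dim M'_0=(s-2^i\dim M_0)+2^ig,
\]
which lies between $0$ and $i2^ie+2^i(i+2)e=(i+1)2^{i+1}e$.
\end{proof}

\section{Chains of small dimension}\label{sec:small}

We first prove Proposition~\ref{prop:small}. The idea is the one in Hurwitz's
argument that products of anticommuting matrices are linearly independent.

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Choose an orthonormal basis $v_1,v_2,\dots$ of $V$. We compute in the graded
algebra generated by $V$ and a central element $t$ of degree $2$, subject to
$v^2=q(v)t$. For a set $J$ of indices, let $v_J$ be the product of the
corresponding basis vectors in increasing order.

The space $\bigoplus_{j=0}^k\Hom(X_j,X_{j+k})$ has dimension at most $(k+1)R^2$.
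So there is a combination $\omega=\sum_{|J|=k}c_Jv_J$, with some $c_I\ne0$, that
acts as zero on each of $X_0,\dots,X_k$.

For a homogeneous element $a$, put $\partial_ia=v_ia-(-1)^{\deg a}av_i$. Then
$\partial_i$ commutes with multiplication by $t$. Moreover $\partial_iv_J$ equals
$\pm2t\,v_{J\setminus\{i\}}$ if $i\in J$, and is zero otherwise. Applying all the
$\partial_i$ with $i\in I$ to $\omega$ therefore yields $\pm2^kc_It^k$. But the
result is also a linear combination of products $a\omega a'$ with
$\deg a+\deg a'=k$, and each such product annihilates $X_0$.
\end{proof}

\subsection{Chains of length three}
Theorem~\ref{thm:sqrt} needs a sharper vanishing statement, one that applies after
a single derivation. The second half of its proof uses known arguments about
locally dependent operators \cite{BS} and about slice rank \cite{CM}.

\begin{lemma}\label{lem:three}
Let $M$ be a chain of length $3$ over a space $V$ of dimension $r\ge2$, with
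$\dim M_1\le R$ and $\dim M_2\le R$. Let $a>4R/(r-1)$ be an integer. Then there are
subspaces $V_1\subseteq V$, $A\subseteq M_0$ and $B\subseteq M_3^*$, each of
codimension at most $a^2$, such that $\beta(tv\alpha)=0$ for all $v\in V_1$,
$\alpha\in A$ and $\beta\in B$.
\end{lemma}

\begin{proof}
If $\dim M_0<a$, take $A=0$. Otherwise, define $\mu\colon M_0\times M_3^*\to V^*$
by $\mu(\alpha,\beta)(v)=\beta(tv\alpha)$. Let $P\subseteq M_0$ and
$Q\subseteq M_3^*$ have dimension at most $a$, and let $\Theta$ be the span of
$\mu(P,Q)$. We claim that $\theta=\dim\Theta$ is less than $a^2$.

Consider the tensors $\sum\alpha_i\otimes w_i\otimes\beta_i$ in
$P\otimes V\otimes Q$ for which
\[
\sum w_i\alpha_i\otimes\beta_i=0\ \text{ in }M_1\otimes Q,\qquad
\sum\alpha_i\otimes(\beta_i\circ w_i)=0\ \text{ in }P\otimes M_2^*.
\]
They form a subspace $S$ of codimension at most $2aR$. For a tensor in $S$ and any
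$u,v\in V$, both $\sum\beta_i(uvw_i\alpha_i)$ and $\sum\beta_i(w_iuv\alpha_i)$
vanish. The identity
\[
wuv-uvw=b(w,u)\,tv-b(w,v)\,tu
\]
then shows that $\sum b(w_i,-)\otimes\mu(\alpha_i,\beta_i)$ is symmetric. This
expression defines a surjection $P\otimes V\otimes Q\to V^*\otimes\Theta$. The
symmetric tensors in $V^*\otimes\Theta$ lie in $\Theta\otimes\Theta$, so they form
a space of dimension $\theta(\theta+1)/2$. Since $\theta\le r$, we obtain
\[
\tfrac12\theta(r-1)\le r\theta-\tfrac12\theta(\theta+1)\le2aR,
\]
and the claim follows.

Now fix $P$ of dimension $a$. Choose $\beta_1,\dots,\beta_h$, with $h\ge0$ as large
as possible, such that $\Theta=\sum_i\mu(P,\beta_i)$ has dimension $ha$. The claim
gives $h<a$. By maximality, none of the maps
$\mu(-,\beta)\colon P\to V^*/\Theta$ is injective. Take one of greatest rank, and
a vector $\alpha\ne0$ in its kernel. By Lemma~\ref{lem:generic},
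\[
\mu(\alpha,M_3^*)\subseteq\Theta+\mu(P,\beta),
\]
so $\mu(\alpha,-)$ has rank less than $a^2$.

Thus the closed cone of vectors $\alpha$ for which $\mu(\alpha,-)$ has rank less
than $a^2$ meets every $a$-dimensional subspace of $M_0$ nontrivially. It therefore
has an irreducible component $Y$ of codimension less than $a$. Take $\alpha\in Y$
at which the rank is greatest. Let $A=T_\alpha Y$, let $B$ be the kernel of
$\mu(\alpha,-)$, and let $V_1$ be the annihilator of its image. One more
application of Lemma~\ref{lem:generic} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sqrt}]
Consider chains of length $2$ in which $t$ is bijective; no form is required. For
such a chain write $r=\dim V$, $s=\dim M_0$ and $n=\dim M_1$, and note that
$n\ge s$. Call a real number $K$ \textbf{attainable} if there is a sequence of such
chains, over algebraically closed fields of characteristic not $2$, with
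\[
s\to\infty,\qquad s^2/r^3\to0,\qquad n/s\to K.
\]
If the theorem failed for some $\epsilon$, there would be a sequence of formulas
with $s^2/r^3\to0$ and $r\le n<(\sqrt2-\epsilon)s$. Then $s\to\infty$, and some
$K<\sqrt2$ would be attainable.

We show that if $K<2$ is attainable, then so is some number not exceeding
\[
f(K)=\frac{2(K-1)}{2-K}.
\]
This suffices. Indeed, $f$ is continuous and $f(K)<K$ for $1\le K<\sqrt2$, so the
infimum of the attainable numbers cannot lie in that interval.

Let $M$ be a chain far out in a sequence attaining $K$, and use the notation of
Section~\ref{sec:derived}. Then $\rho_0+\rho_1\le n$. After replacing $M$ by the
transposed chain $M_2^*,M_1^*,M_0^*$ if necessary, we may assume that
$\rho_0\le n/2$. The spaces of $M'$ have dimensions
\[
s-\rho_0,\qquad\rho_0,\qquad\rho_1,\qquad s-\rho_1.
\]
Because $t$ is bijective on $M_0$, the map $t\colon M'_0\to M'_2$ is injective and
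$t\colon M'_1\to M'_3$ is surjective.

Apply Lemma~\ref{lem:three} to $M'$ with $R=s$ and $a=\lfloor4s/(r-3)\rfloor+1$.
Along our sequence, $a^2$ is both $o(r)$ and $o(s)$. Choose a nondegenerate
subspace $V_2\subseteq V_1$ of dimension at least $r-2-2a^2$, and a complement $C$
to $tA$ in $M'_2$. The lemma says that
\[
N_0=A,\qquad N_1=\{w\in M'_1:\beta(tw)=0\text{ for all }\beta\in B\},\qquad
N_2=M'_2/C
\]
is a chain over $V_2$. In it $t$ is bijective, and
\[
s-\tfrac n2-a^2\le\dim N_0\le s,\qquad
\dim N_1=\rho_0-\dim B\le n-s+a^2.
\]
So $\dim N_0\to\infty$ and $(\dim N_0)^2/(\dim V_2)^3\to0$, while the upper limit
of $\dim N_1/\dim N_0$ is at most $f(K)$. A subsequence of the chains $N$ therefore
attains a number not exceeding $f(K)$.
\end{proof}

\end{document}
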